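\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hh}{\widehat{h}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gr}{Gr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title{Uniform boundedness for automorphisms of K3 surfaces over function fields}
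\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be an automorphism of positive entropy of a non-isotrivial K3 or Enriques surface $X$ over the function field $K$ of a complex curve. We bound the number of $K$-rational periodic points of $f$, away from its periodic curves, in terms of the degrees of $X$ and $f$ and the gonality of $K$. The same bound holds for the points whose canonical height is at most a small fixed multiple of the Hodge height of $X$. For these surfaces, this proves the function field analogues of the uniform boundedness conjecture of Morton and Silverman and of Lang's height conjecture.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:Intro}

Fix a smooth complex projective curve with function field $K$, and a K3 or Enriques surface $X$ over $K$, embedded in projective space by a very ample line bundle $A$. An automorphism $f$ of $X$ is called \emph{loxodromic} if its dynamical degree
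$$\lambda:=\lim_{m\to\infty}(A\cdot f^{m*}A)^{1/m}$$
is greater than $1$. Equivalently, $f$ has positive entropy on the complex fibers. Two heights are attached to this situation:
\begin{enumerate}[label=(\Roman*)]
\item The \emph{canonical height} of Silverman \cite{Sil91} and Kawaguchi \cite{Kawaguchi}. It is the function $\hh=\hh_++\hh_-$ on $X(\Kbar)$, where
$$\hh_\pm(x):=\lim_{m\to\infty}\lambda^{-m}h(f^{\pm m}(x))$$
and $h$ is the Weil height. It vanishes at periodic points.
\item The \emph{Hodge height} $h(X)$, which is the degree of the Hodge line bundle (Section \ref{sec:Hodge}). It is positive unless $X$ is isotrivial.
\end{enumerate}
The analogy with elliptic curves predicts that the number of rational periodic points is uniformly bounded, and that $\hh(x)/h(X)$ is uniformly bounded below at the other rational points. For endomorphisms of projective space over number fields, these predictions are conjectures of Morton and Silverman \cite{MS} and of Silverman, after Lang \cite[Conjecture 4.98]{Sil07}. We prove both in the setting above. Say that $(X,A,f)$ has \emph{degree at most $D$} if $A^2\le D$ and $A\cdot f^*A\le D$.

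\medskip
\noindent\textsc{Theorem \ref{thm:Main}.} \textit{Given $D$ and $\gamma$, there are $N$ and $c>0$ with the following property. Suppose that $K$ has gonality at most $\gamma$, that $X$ is not isotrivial, that $f$ is loxodromic, and that $(X,A,f)$ has degree at most $D$. Then at most $N$ points $x\in X(K)$ outside the periodic curves of $f$ satisfy $\hh(x)\le c\,h(X)$.}
\medskip

The constants do not depend on the genus of $K$ or on the number of singular fibers. Both exclusions are needed. A constant loxodromic automorphism has infinitely many isolated periodic points, and $\hh$ vanishes identically on a periodic curve.

\subsection{Implications for periodic points}

\begin{cor}\label{cor:Periodic}
Under the hypotheses of Theorem \ref{thm:Main}, at most $N(D,\gamma)$ periodic points of $f$ outside its periodic curves are rational over $K$.
\end{cor}

For example, let $X\subset\P^2\times\P^2$ be a smooth intersection of divisors of bidegrees $(1,1)$ and $(2,2)$ whose two projections are finite. These are the surfaces of \cite{Sil91}. The product $f$ of the two covering involutions is loxodromic and has no periodic curves. For $A=\cO(1,1)$ we have $A^2=12$ and $A\cdot f^*A=84$. So if $X$ is not isotrivial, the number of rational points with finite orbit is bounded in terms of the gonality alone.

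Over function fields, uniform boundedness was proved for $z^d+c$ by Doyle and Poonen \cite{DP}, and for further families on $\P^1$ by Doyle and Faber \cite{DF}. Bakker and Tsimerman \cite{BT} bounded the torsion of abelian varieties with real multiplication, and Looper and Yap \cite{LY} treated all abelian varieties in characteristic zero; see also Gao and Gu \cite{GG}. Lang's height conjecture for elliptic curves over $K$ is a theorem of Hindry and Silverman \cite{HS}. For other surface automorphisms, the finiteness theorems that we know of concern one automorphism at a time (Chatzidakis and Hrushovski \cite{CH}, Zhang \cite{Zhang}). We know of no earlier uniform bound for K3 automorphisms that do not come from abelian surfaces.

A non-rational minimal surface with a loxodromic automorphism is abelian, K3 or Enriques \cite{Cantat}, so Corollary \ref{cor:Periodic} deals with the remaining non-rational cases. Our proof does not cover rational surfaces, and it does not give explicit constants.

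\subsection{Implications for canonical heights and an application to points of bounded degree}

The constants depend on $K$ only through its gonality, so the theorem also applies to algebraic points. In Section \ref{sec:Application} we deduce:

\medskip
\noindent\textsc{Proposition \ref{prop:Application}.} \textit{Given $D$ and $\gamma$, there are $N'$ and $c'>0$ such that the following holds for every non-isotrivial loxodromic $(X,A,f)$ of degree at most $D$. Among the points $x\in X(\Kbar)$ outside the periodic curves for which $K(x)$ has gonality at most $\gamma$, at most $N'$ are periodic, and all the others satisfy $\hh(x)\ge c'h(X)$.}

\subsection{Organization}
Section \ref{sec:Background} collects what we need about surface automorphisms, Hodge heights, prolongations, ultraproducts and log smooth models. Theorem \ref{thm:Main} is proved in Section \ref{sec:Proof}, and Proposition \ref{prop:Application} in Section \ref{sec:Application}.

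The proof differentiates rational points, as in the work of Grauert \cite{Grauert}, Bogomolov \cite{Bogomolov} and Buium \cite{Buium}. If there were too many small points, the dynamics would force their derivatives to be Zariski dense. The nef classes $f^{m*}A+f^{-m*}A$ have large volume but small degree on these points. An inequality between mixed intersection numbers then shows that the derivatives cannot destabilize the cotangent bundle, and this contradicts $h(X)>0$. That inequality is a uniform, relative version of Yuan's use of Siu's bigness criterion \cite{Yuan}. We keep track of uniformity by taking ultraproducts of fields with heights, an idea from the theory of globally valued fields \cite{GVF}.

\subsection{Conventions}
We regard $K$ as a finite extension of $\C(t)$, and put $\Kbar=\overline{\C(t)}$ and $\partial=d/dt$. The Weil height $h$ on $\P^a(\Kbar)$ is normalized so that a point over $\C(t)$ has height equal to the degree of the corresponding map $\P^1\to\P^a$. The ratio $\hh(x)/h(X)$ does not depend on the choice of $t$. Projective bundles and Grassmannians parametrize quotients. A property holds for \emph{general} points if it holds outside a proper Zariski closed subset. That subset may be defined over an extension field, since Zariski density is preserved by field extension.

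\section{Background}\label{sec:Background}

\subsection{Loxodromic automorphisms}\label{sec:Lox}
Let $f$ be a loxodromic automorphism of a smooth projective surface over an algebraically closed field of characteristic zero, and let $A$ be ample. On the real N\'eron--Severi space, $f^*$ has simple eigenvalues $\lambda$ and $\lambda^{-1}$, and its other eigenvalues have modulus $1$. The limits $\theta_\pm=\lim\lambda^{-m}f^{\pm m*}A$ are nef eigenvectors, and $\theta:=\theta_++\theta_-$ satisfies $\theta^2>0$ (see \cite{Cantat}). It follows that:
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} A numerical class fixed by a power of $f^*$ is orthogonal to $\theta$.
\item\label{L2} We have $\theta\equiv\delta A+E$ with $\delta>0$ and $E$ an effective real divisor.
\item\label{L3} The classes $\lambda^{-|m|}f^{m*}A$ are bounded, and their intersection numbers with $A$ are bounded away from $0$.
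\end{enumerate}
On an abelian surface, $\theta$ is ample.

\begin{thm}[Cantat and Favre \cite{CF}]\label{thm:CF}
Suppose that a loxodromic automorphism $f$ of a smooth projective surface $Y$ preserves a singular foliation. Then $f$ is a Kummer example. In particular there are an abelian surface $J$, an automorphism $g$ of the variety $J$, and a dominant rational map $\psi:J\dashrightarrow Y$ with $\psi\circ g=f\circ\psi$.
\end{thm}

This is proved over $\C$. It applies over $\Kbar$, which is isomorphic to $\C$ as a field.

\subsection{The Hodge height}\label{sec:Hodge}
Let $X$ be a K3 or Enriques surface over $\Kbar$. Let $\widetilde X$ be $X$ in the first case, and its K3 double cover in the second. Choose a finite cover $B\to\P^1$ over which $\widetilde X$ has a semistable model $\pi:\mathcal X\to B$, and set
$$h(X):=\frac{\deg\pi_*\omega_{\mathcal X/B}}{\deg(B/\P^1)}.$$
The line bundle $\pi_*\omega_{\mathcal X/B}$ is the canonical extension of the Hodge bundle $H^{2,0}$. When the monodromy is unipotent, canonical extensions commute with pullback, so $h(X)$ is well defined. The extended Hodge bundle of a polarized family of K3 surfaces with unipotent monodromy and generically injective Kodaira--Spencer map is big, over a base of any dimension \cite{Kawamata}. In particular, $X$ is non-isotrivial if and only if its Kodaira--Spencer class is nonzero, and if and only if $h(X)>0$.

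Suppose that $(X,A,f)$ has degree at most $D$. We always embed $X$ by the complete linear system $|A|$, in a projective space $\P^a$ with $a\le D/2+1$. The graph of $f$ in $\P^a\times\P^a$ has one of finitely many Hilbert polynomials. We fix projective embeddings of the corresponding Hilbert schemes, and define the \emph{height of the embedded pair} $(X,f)$ to be the height of the Hilbert point of the graph.

\begin{lem}\label{lem:Model}
There is a constant $C=C(D)$ such that, after a linear change of coordinates over $\Kbar$, the embedded pair $(X,f)$ has height at most $C\,h(X)$.
\end{lem}
\begin{proof}
The Hilbert points in question form a constructible set, defined over $\C$ and stable under $\PGL_{a+1}$. Let $T$ be an irreducible, locally closed, stable subset of it. By Noetherian induction, it is enough to treat the $\Kbar$-points of a dense open subset of $T$.

Choose a subvariety $T_1\subset T$ that meets a general orbit in a nonempty finite set. A K3 or Enriques surface has only countably many line bundles and automorphisms, so each isomorphism class of surfaces accounts for countably many orbits. Hence the family over $T_1$ has generically injective Kodaira--Spencer map. After a generically finite base change, we may assume that $T_1$ is the complement of a normal crossings divisor in a smooth projective variety $\overline T_1$ mapping to the Hilbert scheme, and that the K3 covers form a family over $T_1$ with unipotent monodromy. Its extended Hodge bundle $\Lambda$ is big. So for some $C$, the difference between $C\Lambda$ and the pullback of the hyperplane class of the Hilbert scheme is an effective divisor. Every $\Kbar$-point of $T_1$ outside this divisor satisfies the required inequality, and the orbits of these points contain a dense open subset of $T$.
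\end{proof}

\subsection{Prolongations}
Let $(k,\partial)$ be a differential field of characteristic zero and $V$ a smooth $k$-variety. There is an extension
$$0\to\cO_V\,dt\to\cE_V\to\Omega_{V/k}\to0$$
with a universal derivation $d:\cO_V\to\cE_V$ such that $dc=(\partial c)\,dt$ for $c\in k$. Its class is the Kodaira--Spencer class. When $k=\C(t)$, the sheaf $\cE_V$ is the cotangent sheaf of the total space of the family, restricted to the generic fiber.

The \emph{prolongation} of $V$ is the affine bundle $\tau V:=\P(\cE_V)\smallsetminus\P(\Omega_{V/k})$. Its sections are the derivations of $\cO_V$ that extend $\partial$. A point $x\in V(k)$ has a \emph{derivative} $\nabla x\in\tau V(k)$, namely the quotient $du\mapsto\partial(u(x))\,dt$ of the fiber of $\cE_V$ at $x$. Both $\tau$ and $\nabla$ are functorial. The formation of $\tau$ commutes with products, \'etale pullback and extension of differential fields. See \cite{Buium}.

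\subsection{Ultraproducts and heights}\label{sec:Ultra}
Fix a nonprincipal ultrafilter on the positive integers, and a sequence $H=(H_i)$ of positive integers. We denote ultrapowers by a star. A variety, map or section over ${}^*\Kbar$ is described by finitely many coefficients, so it is represented by a sequence of such objects of bounded degree over $\Kbar$. We pass between the two by \L o\'s's theorem. Inequalities between sequences are meant for almost all $i$. We write $O(H)$ for a quantity bounded by $CH$ for some real $C$, and $o(H)$ for one bounded by $\varepsilon H$ for every real $\varepsilon>0$. Set
$$\bL:=\{y\in{}^*\Kbar: h(y)=O(H)\},\qquad \bF:=\bL\cap{}^*(\C(t)).$$
Then $\bL$ is an algebraically closed field, and $\bF$ is a differential field containing ${}^*\C$, $t$ and $t^H$. A point of projective space is defined over $\bL$ if and only if its height is $O(H)$.

For varieties and divisors defined over $\bL$, Weil's height machine holds with $O(H)$ in place of $O(1)$, uniformly in the point. Indeed, finitely many divisors and linear equivalences spread out over a complex projective variety $M$ with $\C(M)\subset\bL$. The error terms are bounded by a multiple of an ample height on $M$, as in \cite{CS}, and at our point of $M$ that height is $O(H)$.

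Now let $P$ be a geometrically integral closed subvariety of a product $\Pi$ of projective spaces over $\bF$, of dimension $w-1\ge1$. Let $\cP_i$ be the closure of its $i$-th representative in the complex variety $\P^1\times\Pi$, and let $\Phi$ be the class of a fiber over $\P^1$. We usually drop the index $i$. A point $x\in P(\bF)$ gives a section of $\cP\to\P^1$, which we also call $x$. A divisor class on $\cP$ is \emph{admissible} if it is a combination of $H\Phi$ and the hyperplane classes of the factors of $\Pi$, with nonnegative rational coefficients independent of $i$. Admissible classes are nef. We need a uniform form of Siu's criterion \cite[Theorem 2.2.15]{Lazarsfeld}.

\begin{lem}\label{lem:Siu}
The intersection number of any $w$ admissible classes is $O(H)$. If $N_1$ and $N_2$ are admissible and
$$N_1^w-w\,N_1^{w-1}N_2\ge\delta H$$
for some real $\delta>0$, then $(N_1-N_2)\cdot x\ge0$ for general $x\in P(\bF)$.
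\end{lem}
\begin{proof}
First let $Y\subset\P^r_{\bF}$ be any closed subscheme, of dimension $n$, and let $\cY\subset\P^1\times\P^r$ be its flat closure. We claim that
\begin{align}\label{eq:RR}
\cO(1)^{n+1}\cdot\cY=O(H),\qquad h^0(\cY,\cO(k))=\frac{\cO(1)^{n+1}\cdot\cY}{(n+1)!}\,k^{n+1}+O(Hk^n)
\end{align}
for $k\ge k_0$, where $k_0$ and the implied constants are independent of $i$ and $k$.

All fibers of $\cY$ have the same Hilbert polynomial, so their regularity is bounded by some $k_0$. For $k\ge k_0$, the higher direct images of $\cO(k)$ on $\P^1$ vanish, and its direct image is a locally free quotient of a trivial bundle, hence has no $H^1$. Thus $h^0(\cY,\cO(k))=\chi(\cY,\cO(k))$. This is a polynomial in $k$ with the stated leading term. It also equals the rank plus the degree of the direct image. That degree is the height of the $k$-th Hilbert point of $Y$, which is defined over $\bF$, so it is $O(H)$ for each fixed $k$. Interpolation at $n+2$ values of $k$ shows that all coefficients of the polynomial are $O(H)$. This proves \eqref{eq:RR}.

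After adding to $\Pi$ a factor $\P^1$ with coordinate $t^H$, we may treat $H\Phi$ as a hyperplane class. The first assertion now follows from \eqref{eq:RR}, applied to a Segre--Veronese embedding.

For the second, add to both $N_1$ and $N_2$ the same small multiple of the sum of all hyperplane classes, and clear denominators. By the first assertion, the hypothesis still holds with some $\delta>0$. Each $N_j$ is now the class of $\cO(1)$ for an embedding $\cP\subset\P^1\times\P^{r_j}$. All but finitely many fibers of $\cP$ are integral of positive dimension, and the hyperplanes containing any one of these have codimension at least two. So a general hyperplane of $\P^{r_2}$ contains no associated point of any fiber, and cuts out a divisor $\cY$ that is flat over $\P^1$. Its generic fiber is defined over $\bF$, since ${}^*\C\subset\bF$. A second general hyperplane shows that $h^0(\cY,kN_1-jN_2)\le h^0(\cY,kN_1)$ for $j\ge0$. Hence, by \eqref{eq:RR},
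\begin{align*}
h^0(\cP,k(N_1-N_2))\ge h^0(\cP,kN_1)-k\,h^0(\cY,kN_1)\ge\frac{\delta H}{w!}\,k^w-O(Hk^{w-1}).
\end{align*}
This is positive for some $k$ independent of $i$. The resulting sections have bounded degree on the generic fiber, so their ultraproduct is a nonzero section of a line bundle on $P$ over ${}^*(\C(t))$. Any $x$ outside its zero locus satisfies $(N_1-N_2)\cdot x\ge0$.
\end{proof}

\subsection{Log smooth models}\label{sec:Log}
Let $Z$ be a geometrically integral projective variety of dimension $n$ over $\bF$. It is defined over a finitely generated subfield $\C(M)\subset\bF$, so it spreads out to a morphism of complex projective varieties $\pi:\cZ\to M$. By Abramovich and Karu \cite[Theorem 2.1]{AK}, after birational modifications of $\cZ$ and $M$ we may assume that both are smooth and that $\pi$ is toroidal with respect to simple normal crossings divisors.

Let $\Delta_M$ be the boundary of $M$, and put $\Delta=\pi^{-1}(\Delta_M)_{\mathrm{red}}$. The other boundary components of $\cZ$ do not occur in the local monomial equations of $\pi$. So $(\cZ,\Delta)\to(M,\Delta_M)$ is log smooth, and
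$$\Omega^{\log}:=\Omega_{\cZ}(\log\Delta)/\pi^*\Omega_M(\log\Delta_M)$$
is locally free of rank $n$. Set $\cK:=\det\Omega^{\log}$.

The inclusion $\C(M)\subset\bF$ is represented by maps $b=b_i:\P^1\to M$ of degree $O(H)$. For almost all $i$, the image is not contained in any given proper closed subset. A general point $x\in Z(\bF)$ is represented by lifts $x:\P^1\to\cZ$ of $b$, so $\cK\cdot x$ is defined.

\section{Main Theorem}\label{sec:Proof}

\begin{thm}\label{thm:Main}
Given $D$ and $\gamma$, there are $N$ and $c>0$ with the following property. Let $K$ be the function field of a complex curve of gonality at most $\gamma$. Let $X$ be a non-isotrivial K3 or Enriques surface, $A$ a very ample line bundle and $f$ a loxodromic automorphism, all defined over $K$, such that $(X,A,f)$ has degree at most $D$. Then at most $N$ points $x\in X(K)$ outside the periodic curves of $f$ satisfy $\hh(x)\le c\,h(X)$.
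\end{thm}
\begin{proof}
Suppose not. Then for each $i$ there are a field $K_i$ with $[K_i:\C(t)]\le\gamma$, a triple $(X_i,A_i,f_i)$ as in the statement, and $i$ distinct points of $X_i(K_i)$ outside the periodic curves with $\hh\le h(X_i)/i$. Adjoining an $e$-th root of $t$ and using it as the new coordinate multiplies all heights by $e$, and does not increase the degree of the extension. So we may assume that $h(X_i)\ge1$. Put $H_i=\lceil h(X_i)\rceil$, and use the notation of Section \ref{sec:Ultra}. Let ${}^*K$ be the ultraproduct of the $K_i$, and let $(X,A,f)$ be the resulting triple over ${}^*K$. Thus $h(X)\ge H/2$.

\begin{lem}\label{lem:Normalize}
The automorphism $f$ is loxodromic. The field $\bE:=\bL\cap{}^*K$ is finite over $\bF$, and in suitable coordinates $X$ and $f$ are defined over $\bE$. There are a Zariski dense set $\Sigma\subset X(\bE)$ with $f(\Sigma)=\Sigma$ and a real number $C_0$ such that
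\begin{align}\label{eq:Small}
\text{for each $m\in\Z$, general $x\in\Sigma$ satisfy }h(f^m(x))\le C_0H.
\end{align}
\end{lem}
\begin{proof}
Let $p(T)$ be the minimal polynomial of $f^*$ on the span of the classes $f^{m*}A$ in $\Pic(X)\otimes\Q$. For almost all $i$, the relation $p(f_i^*)A_i=0$ holds on $X_i$, and the first $\deg p$ numbers $A_i\cdot f_i^{m*}A_i$ agree with those for $X$. Then all of these numbers agree. So $f$ and $f_i$ have the same dynamical degree $\lambda>1$. Let $p_1$ be the scalar multiple of $p/(T-\lambda)$ with $p_1(\lambda)=1$. Then $\theta_+=p_1(f^*)A$.

By Lemma \ref{lem:Model}, there are coordinates over ${}^*\Kbar$ in which $X$ and $f$ are defined over $\bL$. Let $T$ act on sequences by the shift. By the height machine, for every point $x$ of $X_i$ the sequence $\alpha_m=h(f_i^m(x))$ satisfies $p(T)\alpha=O(H)$, uniformly in $x$ and $m$. So $\beta=p_1(T)\alpha$ satisfies $\beta_{m+1}=\lambda\beta_m+O(H)$. The roots of $p_1$ have modulus at most $1$, so $\lambda^{-m}\alpha_m$ and $\lambda^{-m}\beta_m$ have the same limit, which is $\beta_0+O(H)$. In other words, $\hh_+=h_{\theta_+}+O(H)$. The same argument applies to $\hh_-$. By \ref{L2}, there is a real $C$ such that
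\begin{align}\label{eq:Compare}
h(x)\le C\,(\hh(x)+H)\qquad\text{for general }x\in X({}^*\Kbar).
\end{align}

Let $S$ be the set of $x\in X({}^*K)$ with $\hh(x)=o(H)$ whose representatives lie outside the periodic curves. It is infinite. It is invariant under $f$ and $f^{-1}$, because $\hh(f^m(x))\le\lambda^{|m|}\hh(x)$. If its Zariski closure were not $X$, that closure would have a periodic curve as a component, and this curve would contain points of $S$. That is impossible by \L o\'s's theorem. So $S$ is dense.

Choose $a+2$ points of $S$ that are in linearly general position and satisfy \eqref{eq:Compare}. They are defined over $\bL$. Take the coordinates in which they form the standard frame. These differ from the original coordinates by an element of $\PGL_{a+1}({}^*K)$, and from the ones just used by an element of $\PGL_{a+1}(\bL)$. So $X$ and $f$ are now defined over $\bE$, and \eqref{eq:Compare} still holds with a larger $C$. The set $\Sigma:=S\cap X(\bE)$ is invariant. By \eqref{eq:Compare}, it contains the general points of $S$ and satisfies \eqref{eq:Small} with $C_0=2C$.

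Finally, conjugate elements of $\Kbar$ have the same height. So the minimal polynomial over ${}^*(\C(t))$ of any element of $\bE$ has coefficients in $\bF$, and it has degree at most $\gamma$. Hence $[\bE:\bF]\le\gamma$.
\end{proof}

The next lemma concerns a single surface over $\Kbar$. It excludes two kinds of differential equation.

\begin{lem}\label{lem:NoODE}
Let $f$ be a loxodromic automorphism of a non-isotrivial K3 or Enriques surface $X$ over $\Kbar$.
\begin{enumerate}[label=(\alph*)]
\item No rational section of $\tau X$ has polar divisor orthogonal to $\theta$.
\item There is no nonempty hypersurface $V\subset\tau X$, with all components dominating $X$, whose closure in $\P(\cE_X)$ has $f$-invariant linear equivalence class.
\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $\xi$ be such a section, regarded as a derivation extending $\partial$. By the Hodge index theorem and adjunction, its polar curves form a negative definite configuration of $(-2)$-curves. Contract them to rational double points on a surface $X_0$. Since $X_0$ is normal, $\xi$ preserves $\cO_{X_0}$. It also preserves the maximal ideal of each singular point. Otherwise, by Zariski's lemma \cite[Lemma 4]{Zariski}, the completed local ring would be a power series ring over a normal ring of dimension one, and hence regular. So $\xi$ extends to the blowup of the singular points. Rational double points are resolved by repeating such blowups, so $\xi$ is regular on $X$. Then the Kodaira--Spencer class of $X$ vanishes, a contradiction.

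(b) Suppose that $V$ exists. It is cut out by a section of $\Sym^k\cE_X\otimes N$, where $k\ge1$ and $f^*N\cong N$. The leading term of this section is a nonzero element of $H^0(\Sym^k\Omega_X\otimes N)$. An eigenvector of $f^*$ in this space defines an invariant divisor in $\P(\Omega_X)$. Let $Y$ be a component of it that dominates $X$. A power of $f$ preserves $Y$ and the tautological foliation on $Y$. Since $Y$ has nonnegative Kodaira dimension, that power acts as a loxodromic automorphism of the minimal model of $Y$. Replace $f$ by this power. Theorem \ref{thm:CF} gives an abelian surface $J$, a loxodromic automorphism $g$, and a dominant equivariant map $J\dashrightarrow X$.

Pull $V$ back over the open set where this map is \'etale, and take the closure. We obtain a hypersurface $V'\subset\tau J$, cut out by a section of $\Sym^k\cE_J\otimes N'$ for some line bundle $N'$. The iterates of $V$ lie in one linear system, so the iterates of $V'$ have bounded degree. Thus the numerical class of $N'$ is periodic, and by \ref{L1} it is orthogonal to an ample class. On the other hand, $\Omega_J$ is trivial, so the leading term of the equation of $V'$ gives a nonzero section of $N'$. Hence $N'$ is trivial.

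We have found a nonzero $q\in\Sym^kH^0(\Omega_J)$ that lifts to $H^0(\Sym^k\cE_J)$. Let $\omega_1,\omega_2$ be a basis of $H^0(\Omega_J)$, and let $\kappa:H^0(\Omega_J)\to H^1(\cO_J)$ be the Kodaira--Spencer map. The first obstruction to lifting $q$ is
$$\sum_j\frac{\partial q}{\partial\omega_j}\otimes\kappa(\omega_j)\in\Sym^{k-1}H^0(\Omega_J)\otimes H^1(\cO_J).$$
It vanishes, so $\kappa$ is not injective.

The eigenvalues of $g^*$ on $H^0(\Omega_J)$ are complex constants of moduli $\lambda(g)^{\pm1/2}$, so they are distinct. Choose an eigenvector $\omega\in\ker\kappa$. Its Gauss--Manin derivative lies in $H^0(\Omega_J)$ and has the same eigenvalue, so it is a multiple of $\omega$. Thus $\omega$ spans a flat line in $H^1_{\mathrm{dR}}(J)$. By Deligne \cite[4.2.8]{Deligne}, a rank one local subsystem of a polarizable integral variation of Hodge structure has finite monodromy. The theorem of the fixed part \cite[4.1.2]{Deligne} then shows that the largest isotrivial abelian subvariety of $J$ is nonzero. This subvariety is preserved by the linear part of $g$, so by \ref{L1} it is not a curve. Hence $J$ is isotrivial. An \'etale cover of $J$ dominates $\widetilde X$, so the periods of $\widetilde X$ are constant. By the local Torelli theorem $X$ is isotrivial, a contradiction.
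\end{proof}

We return to the ultraproduct. Let $R$ be the Weil restriction of $X$ from $\bE$ to $\bF$, and let $\phi$ be its automorphism induced by $f$. Then $\Sigma\subset R(\bF)$. Over $\overline{\bF}$, the variety $R$ is the product $X^{(1)}\times\cdots\times X^{(s)}$ of the conjugates of $X$. By the last paragraph of the proof of Lemma \ref{lem:Normalize}, each $X^{(j)}$ is represented by conjugates over $\C(t)$ of the surfaces $X_i$. In particular it has Hodge height $h(X)$, and Lemma \ref{lem:NoODE} holds for it by \L o\'s's theorem.

\begin{lem}\label{lem:Dense}
There is a geometrically integral subvariety $Z\subset R$ over $\bF$, invariant under a power of $\phi$ and dominating every $X^{(j)}$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item After renumbering, $Z\to X^{(1)}\times\cdots\times X^{(r)}$ is dominant and generically finite for some $r\ge1$.
\item The derivatives of the points of $\Sigma$ in the smooth locus $Z^\circ$ of $Z$ are Zariski dense in $\tau Z^\circ$.
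\end{enumerate}
\end{lem}
\begin{proof}
The Zariski closure of $\nabla\Sigma$ in $\tau R$ is invariant. Its components have dense sets of $\bF$-points, so they are geometrically integral. Some component $W$ dominates $X^{(1)}$, and hence every $X^{(j)}$ by Galois conjugation. Replace $f$ and $\phi$ by a power so that $W$ is invariant, and let $Z$ be the closure of its image in $R$.

(a) Let $r$ be maximal such that $Z$ dominates a product of $r$ factors, say $T=X^{(1)}\times\cdots\times X^{(r)}$. For $j>r$, let $V$ be the image of $Z$ in $T\times X^{(j)}$. By maximality, its general fiber $V_z\subset X^{(j)}$ is a proper subset. Suppose that it is a curve. Its numerical class is independent of the general point $z\in T$, and $f(V_z)=V_{\phi(z)}$. So $V_z\cdot\theta=0$ by \ref{L1}. But these curves sweep out $X^{(j)}$, which contradicts \ref{L2}. Hence $V_z$ is finite for every $j>r$, which proves (a).

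(b) Over $Z^\circ$, the variety $W$ is contained in $\tau Z^\circ$, which is irreducible of dimension $4r$. So it suffices to prove, by induction on $j\le r$, that $W$ dominates
$$\tau X^{(1)}\times\cdots\times\tau X^{(j)}\times X^{(j+1)}\times\cdots\times X^{(r)}.$$
The case $j=0$ is (a). For $j\ge1$, write this product as $T\times\tau X^{(j)}$, and let $V$ be the closure of the image of $W$. By induction, $V$ dominates $T\times X^{(j)}$. So for general $z\in T$, the fiber $V_z$ has pure dimension $2$, $3$ or $4$, and its components dominate $X^{(j)}$. As before, $f$ carries $V_z$ to $V_{\phi(z)}$.

Suppose that the dimension is $3$. The Picard scheme of $\P(\cE_{X^{(j)}})$ is discrete, so the class of the closure of $V_z$ is independent of general $z$. It is therefore invariant, contrary to Lemma \ref{lem:NoODE}(b).

Suppose that the dimension is $2$. Taking barycenters in the fibers of the affine bundle $\tau X^{(j)}$ turns $V_z$ into a rational section $\xi_z$, and $f$ carries $\xi_z$ to $\xi_{\phi(z)}$. The class of the polar divisor of $\xi_z$ is independent of general $z$, so it is invariant. This contradicts \ref{L1} and Lemma \ref{lem:NoODE}(a). Hence the dimension is $4$.
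\end{proof}

From now on we replace $\Sigma$ by $\Sigma\cap Z^\circ$, and put $n=\dim Z=2r$. The exterior product of the conjugates of $A$ descends to $R$ and embeds it in a projective space over $\bF$. We write $A$ for its restriction to $Z$. The height of $x$ in this embedding is $s$ times its height on $X$, up to a uniform $O(H)$. So \eqref{eq:Small} holds for $(Z,\phi)$, with a new constant $C_0$.

\begin{lem}\label{lem:Growth}
After replacing $\phi$ by a power, there is an integer $d\ge2$ such that $\phi$ and $\phi^{-1}$ are given on a dense open subset of $Z$ by forms of degree $d$ over $\bF$, and such that $v_m:=(\phi^{m*}A+\phi^{-m*}A)^n$ satisfies
$$\lim_{m\to\infty}v_m/d^{m(n-1)}=\infty.$$
\end{lem}
\begin{proof}
By \ref{L3}, there is a constant $C$ such that $C\lambda^qA-f^{\pm q*}A$ is ample on each factor for all $q\ge1$. Put $d=\lceil C\lambda^q\rceil+3$. By Kodaira vanishing and Castelnuovo--Mumford regularity, $dA-f^{\pm q*}A$ is globally generated on each factor. Hence $dA-\phi^{\pm q*}A$ has a nonzero section on $Z$. For large $q$, all sections of $dA$ on $Z$ are restrictions of forms. So $\phi^{\pm q}$ are given by forms of degree $d$.

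On each factor, $(f^{m*}A+f^{-m*}A)^2\ge2A\cdot f^{2m*}A$, and by \ref{L3} this is at least a positive constant times $\lambda^{2m}$. By Lemma \ref{lem:Dense}(a), the number $v_m$ formed with $\phi^q$ is then at least a positive constant times $\lambda^{qmn}$. For large $q$ we have $\lambda^{qn}>d^{n-1}$.
\end{proof}

The next lemma is the main estimate. It says that, along a point of $\Sigma$, a general line bundle quotient of a vector bundle has degree at least the slope, up to an error $\varepsilon H$.

\begin{lem}\label{lem:Slope}
Let $\Gr$ be the Grassmannian of rank $e$ quotients of $\C^\ell$ in its Pl\"ucker embedding, with universal quotient $Q$. Let $\rho:Z\dashrightarrow\Gr$ be a rational map over $\bF$, and let $P\subset Z\times\Gr\times\P^{\ell-1}$ be the bundle $\P(Q)$ over the closure of its graph. For every $\varepsilon>0$, general points $(x,\rho(x),y)\in P(\bF)$ with $x\in\Sigma$ satisfy
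$$h(y)\ge\frac{h(\rho(x))}{e}-\varepsilon H.$$
\end{lem}
\begin{proof}
For $m\ge1$, embed $P$ in a larger product by adding the coordinates $\phi^m(x)$ and $\phi^{-m}(x)$, and let $\cP$ be its closure as in Section \ref{sec:Ultra}. Then $\cP$ is the bundle $\P(Q)$ over a variety $\cY$ of dimension $n+1$, and $w=\dim\cP=n+e$. Consider the following admissible classes: $A$; the sum $L$ of the hyperplane classes of the two new factors; $G=c_1(Q)$; and the hyperplane class $\zeta$ of $\P^{\ell-1}$.

Clear denominators in the forms of Lemma \ref{lem:Growth} and iterate them. This shows that $\phi^{\pm m}$ are given by forms of degree $d^m$ whose coefficients are polynomials in $t$ of degree $O(d^mH)$, uniformly in $m$. Hence there is a constant $C_1$, independent of $m$, such that
$$C_1d^m(A+H\Phi)-(L+H\Phi)$$
is effective on $\cP$. Fix a rational number $0<\eta<1$, and set $\Lambda=\eta(L+H\Phi)$. Since admissible classes are nef, for $j\le n-1$ we get
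\begin{align}\label{eq:Mixed}
\Lambda^j\zeta^{w-1-j}G\le(C_1d^m)^j\,(A+H\Phi)^j\zeta^{w-1-j}G\le C_2\,d^{m(n-1)}H.
\end{align}
The last step uses Lemma \ref{lem:Siu}. The constant $C_2$ is independent of $m$, because the middle intersection number can be computed without the two new factors.

Put $N_1=\zeta+\Lambda$ and $N_2=G/e$. The pushforwards of $\zeta^{e-1}$ and $\zeta^e$ to $\cY$ are $1$ and $G$. Discarding nonnegative terms in the first line, we obtain
\begin{align*}
N_1^w&\ge\Lambda^{n+1}\cdot\cY+\binom wn\Lambda^nG\cdot\cY,\\
w\,N_1^{w-1}N_2&=\frac we\binom{w-1}{n}\Lambda^nG\cdot\cY+\frac we\sum_{j\le n-1}\binom{w-1}{j}\Lambda^j\zeta^{w-1-j}G.
\end{align*}
The two terms containing $\Lambda^nG$ are equal, because $w-n=e$. Moreover,
$$\Lambda^{n+1}\cdot\cY\ge\eta^{n+1}H\,(L^n\Phi\cdot\cY)=\eta^{n+1}v_mH.$$
With \eqref{eq:Mixed}, this gives
$$N_1^w-w\,N_1^{w-1}N_2\ge\bigl(\eta^{n+1}v_m-C_3\,d^{m(n-1)}\bigr)H,$$
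where $C_3$ is independent of $m$. By Lemma \ref{lem:Growth}, we may fix $m$ so that the coefficient of $H$ is positive. Lemma \ref{lem:Siu} now shows that general points satisfy
$$h(y)+\eta\bigl(h(\phi^m(x))+h(\phi^{-m}(x))+H\bigr)\ge\frac{h(\rho(x))}{e}.$$
By \eqref{eq:Small}, for general $x\in\Sigma$ the second term is at most $\eta(2C_0+1)H$. Since $C_0$ does not depend on $m$, we could have chosen $\eta\le\varepsilon/(2C_0+1)$ at the outset.
\end{proof}

Fix a log smooth model $\pi:\cZ\to M$ of $Z$, with the notation of Section \ref{sec:Log}. We estimate $\cK\cdot x$ from both sides.

\begin{lem}\label{lem:Upper}
For every $\varepsilon>0$, the points $x\in\Sigma$ with $\nabla x$ general in $\tau Z^\circ$ satisfy $\cK\cdot x\le\varepsilon H$.
\end{lem}
\begin{proof}
Cover $\cZ$ by finitely many open sets with \'etale coordinates, in each of which $\Delta$ is defined by a product of some of the coordinates. Call the latter the boundary coordinates. The sheaf $\Omega^{\log}$ is generated by the forms $dz/z$ for boundary coordinates and $dz$ for the others.

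For $v\in\P^1$, let $\mu_v$ be the multiplicity of $b^*\Delta_M$ at $v$. Then $\sum\mu_v\le C_4H$ for some real $C_4$. Fix a positive integer $k$. For $0\le j\le k$, choose a rational function $q_j(t)$ whose divisor of zeros is $\sum_v\lfloor j\mu_v/k\rfloor\,v$ and whose poles lie at points with $\mu_v=0$. Take $q_0=1$. These functions have degree $O(H)$, so they belong to $\bF$. Let $u_1,\dots,u_p\in\bF(Z)$ be the list consisting of $t$ and all the functions $z/q_j$, where $z$ runs through all coordinates of all the open sets.

Let $x\in Z(\bF)$ be general. For each index $i$, the fiber of $\cE_{Z^\circ}$ at $x$ is a $\C(t)$-vector space of dimension $n+1$. Inside it we define a vector bundle $\cM_x$ on $\P^1$. Its stalk at $v$ is generated by one form for each $\alpha\le p$: we take $du_\alpha$ if $u_\alpha(x)$ is regular at $v$, and $d(1/u_\alpha)$ if not. The derivative of a regular function is regular, so $\nabla x$ maps $\cM_x$ into $\Omega_{\P^1}$. Its image is therefore a line bundle of degree at most $-2$.

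Now consider the finitely many forms
$$\Bigl(\prod_{\beta\ne\alpha}u_\beta^{\,e_\beta}\Bigr)du_\alpha,\qquad 1\le\alpha\le p,\quad e_\beta\in\{0,1,2\}.$$
They generate $\cE_{Z^\circ}$ generically, so they define a rational map $\rho$ over $\bF$ to a Grassmannian of quotients of rank $n+1$. The variety $P$ of Lemma \ref{lem:Slope} is then birational to $\tau Z^\circ$. Along $x$, these forms generate the twist of $\cM_x$ by twice the sum of the polar divisors of the functions $u_\beta(x)$. The degree of this twisted bundle is $h(\rho(x))$. The degree of its image under $\nabla x$ is $h(y)$, where $(x,\rho(x),y)$ is the point of $P$ corresponding to $\nabla x$. The twist changes both sides of the inequality of Lemma \ref{lem:Slope} by the same amount. So for any $\eta>0$, the points $x\in\Sigma$ with $\nabla x$ general satisfy
\begin{align}\label{eq:Mather}
-2\ge\frac{\deg\cM_x}{n+1}-\eta H.
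\end{align}

Let $\cM_x'$ be the image of $\cM_x$ modulo $dt$. Since $t$ is on our list, $\cM_x$ contains $\Omega_{\P^1}$, and $\nabla x$ splits this inclusion. So $\deg\cM_x'=\deg\cM_x+2$, and \eqref{eq:Mather} gives $\deg\cM'_x\le(n+1)\eta H$.

It remains to compare $\cM_x'$ with $x^*\Omega^{\log}$, which has the same generic fiber. Let $v\in\P^1$, and use an open set containing $x(v)$. For every coordinate $z$, the form $dz$ lies in the stalk of $\cM'_x$ at $v$. A boundary coordinate $z$ divides the local equation of $\pi^*\Delta_M$, so $z(x)$ vanishes at $v$ to an order between $0$ and $\mu_v$. Consecutive values of $\lfloor j\mu_v/k\rfloor$ differ by at most $\lceil\mu_v/k\rceil$. So for some $j$, the function $u=z/q_j$ has order between $0$ and $\mu_v/k$ along $x$ at $v$. Modulo $dt$ we have $du=u\,dz/z$. Therefore
$$\cM'_x\supset x^*\Omega^{\log}\Bigl(-\sum_v\lfloor\mu_v/k\rfloor\,v\Bigr).$$
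Taking degrees, we get $\cK\cdot x\le(n+1)\eta H+nC_4H/k$. The lemma follows on choosing $k$ large and $\eta$ small.
\end{proof}

\begin{lem}\label{lem:Lower}
General points $x\in Z(\bF)$ satisfy $\cK\cdot x\ge r\,h(X)$.
\end{lem}
\begin{proof}
Each $X^{(j)}$ has a nonzero regular bicanonical form, unique up to scaling. By Lemma \ref{lem:Dense}(a), the product of the first $r$ of these pulls back to a nonzero regular bicanonical form on the smooth model of $Z$ given by the generic fiber of $\pi$. Take $x$ outside its zero locus.

Now work at a single index $i$. Choose a finite cover $B\to\P^1$ over which the surfaces $X^{(j)}$ and their K3 covers are defined, and over which the K3 covers have semistable models. Let $\Lambda_j$ be the Hodge bundles of these models. Give $B$ the log structure of a finite set containing the bad points of the models and the points over $\Delta_M$. Let $\cZ_B$ be the normalization of the main component of $\cZ\times_MB$. It is the fiber product in the category of fine saturated log schemes. So it is log smooth over $B$, and its relative log canonical bundle is the pullback of $\cK$ (see \cite{Kato}).

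Let $u$ be a local coordinate centered at a point of $B$, and let $\sigma_j$ be local generators of the $\Lambda_j$ there. The fiber product of the $r$ semistable models is toroidal, and
$$\sigma_1\wedge\cdots\wedge\sigma_r\wedge\frac{du}{u}$$
is a section of its log canonical sheaf. So its square has at most a double pole along every divisor over $u=0$, on every normal birational model. For bicanonical forms, this property is preserved and reflected by pullback under dominant generically finite maps. Indeed, pullback multiplies the quantity $2+(\text{order of vanishing})$ by a ramification index.

The square descends to $X^{(1)}\times\cdots\times X^{(r)}$, and then pulls back to $\cZ_B$. There it has no horizontal poles, and at most double poles over $u=0$. We thus obtain a homomorphism from the pullback of $(\Lambda_1\otimes\cdots\otimes\Lambda_r)^{\otimes2}$ to the pullback of $\cK^{\otimes2}$. It is nonzero along the section $x$. Comparing degrees on $B$ proves the lemma.
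\end{proof}

By Lemma \ref{lem:Dense}(b), some $x\in\Sigma$ satisfies both Lemma \ref{lem:Lower} and Lemma \ref{lem:Upper} with $\varepsilon=1/4$. For this point,
$$H/2\le r\,h(X)\le\cK\cdot x\le H/4.$$
This contradiction proves Theorem \ref{thm:Main}.
\end{proof}

\section{An application to points of bounded degree}\label{sec:Application}

\begin{prop}\label{prop:Application}
Given $D$ and $\gamma$, there are $N'$ and $c'>0$ with the following property. Let $f$ be a loxodromic automorphism of a non-isotrivial K3 or Enriques surface $X$ over the function field $K$ of a complex curve, with $(X,A,f)$ of degree at most $D$. Among the points $x\in X(\Kbar)$ outside the periodic curves for which $K(x)$ has gonality at most $\gamma$, at most $N'$ are periodic, and all the others satisfy $\hh(x)\ge c'h(X)$.
\end{prop}

The gonality of $K(x)$ is at most $[K(x):K]$ times the gonality of $K$. So the proposition covers all points of bounded degree over $K$. It also shows that the gonalities of the curves parametrizing the periodic points outside the periodic curves tend to infinity with the period, uniformly in $(X,A,f)$ of bounded degree.

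\begin{proof}
Let $N$ and $c$ be as in Theorem \ref{thm:Main}, which we apply over $K(x)$. The whole orbit of $x$ is rational over this field, and it avoids the periodic curves.

If $x$ is periodic, its period $m$ is at most $N$. A curve of fixed points of $f^m$ is periodic, so $x$ is an isolated point of the intersection of the graph of $f^m$ with the diagonal. This graph has degree bounded in terms of $D$ and $N$. B\'ezout's theorem then bounds the number of such points.

If $x$ is not periodic, the points $x,f(x),\dots,f^N(x)$ are distinct, so one of them has canonical height greater than $c\,h(X)$. Hence $\hh(x)\ge c\lambda^{-N}h(X)$. Finally, $\log\lambda$ is the translation length of $f^*$ on the hyperbolic space of positive classes. So $\cosh(\log\lambda)\le(A\cdot f^*A)/A^2\le D$, and $\lambda\le2D$. We may take $c'=c\,(2D)^{-N}$.
\end{proof}

\end{document}
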